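# Legendrian knots and Lagrangian discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Lagrangian discs in the 4–ball bounded by an arbitrary Legendrian knot. Their Hamiltonian isotopy classes correspond bijectively to the Hurwitz classes of quasipositive factorizations of a braid representing the transverse push-off. The main step is a comparison between Lagrangian and symplectic discs. As an application, the usual Legendrian representative of the mirror of $9_{46}$ has exactly two orientable Lagrangian fillings.

## 1 Introduction

Mrowka and Rollin [MR] proved the inequality
$$\chi(\Sigma)+\mathrm{tb}+|r|\le 0$$
for a surface $\Sigma$ with Legendrian boundary in a 4–manifold with nonzero monopole invariant. In the 4–ball this is Rudolph's slice-Bennequin inequality, and orientable Lagrangian surfaces realize the equality [Ch]. This paper is about the classification of these extremal surfaces.

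Eliashberg and Polterovich [EP] showed that the standard Legendrian unknot bounds a unique Lagrangian disc. Since then Floer theory has given many lower bounds for the number of fillings of other links [EHK, CG]. Upper bounds are much scarcer. To my knowledge, the only other complete classification is Thomson's, for the Hopf link [Th], and none has been published for a nontrivial knot. We give a combinatorial classification of the Lagrangian discs bounded by any Legendrian knot, and carry out the count for the mirror of $9_{46}$.

### 1.1 Notation and conventions

We give $\mathbb C^2$ its standard form $\omega=d\lambda$, where $\lambda$ is the radial Liouville form. The cone on a subset $K\subset S^3$ is $\widehat K=\{tx: t>0,\ x\in K\}$.

Let $\Lambda\subset S^3$ be an oriented Legendrian knot. A *Lagrangian filling* of $\Lambda$ is a connected, properly embedded Lagrangian surface in $\mathbb C^2$ which agrees with $\widehat\Lambda$ outside a compact set. It is a *Lagrangian disc* if it is diffeomorphic to $\mathbb R^2$. We write $\mathcal L(\Lambda)$ for the set of Lagrangian discs up to compactly supported Hamiltonian isotopy.

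An orientable filling of genus $g$ forces $\mathrm{tb}(\Lambda)=2g-1$ and $r(\Lambda)=0$ [Ch]. We therefore assume throughout that
$$\mathrm{tb}(\Lambda)=-1,\qquad r(\Lambda)=0 .$$

A *symplectic disc* for a transverse knot $T$ is a properly embedded symplectic plane which agrees with $\widehat T$ outside a compact set. We write $\mathcal S(T)$ for the set of these, up to compactly supported isotopy through symplectic discs.

A *half twist* in the braid group $B_n$ is a conjugate of $\sigma_1$. A *factorization* of $\beta\in B_n$ is a tuple of half twists with product $\beta$. A *Hurwitz move* replaces two adjacent entries $(x,y)$ by $(xyx^{-1},x)$, or does the reverse. We write $\mathcal H(\beta)$ for the set of factorizations of $\beta$ up to Hurwitz moves.

### 1.2 Main results

**Theorem A.** *Let $\Lambda$ be a Legendrian knot with $\mathrm{tb}=-1$ and $r=0$. Let $\beta$ be any braid whose closure is transversely isotopic to the positive transverse push-off of $\Lambda$. Then there is a bijection*
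$$\mathcal L(\Lambda)\simeq\mathcal H(\beta).$$

Such a braid can be read off from a grid diagram of $\Lambda$. Taking the trivial braid on one strand, we recover the uniqueness theorem of Eliashberg and Polterovich. The right hand side depends only on the transverse knot, so we also obtain the following.

**Corollary B.** *Two Legendrian knots with $\mathrm{tb}=-1$ and $r=0$ whose positive push-offs are transversely isotopic bound the same number of Lagrangian discs, up to Hamiltonian isotopy.*

Let $\Lambda_{946}$ be the Legendrian knot whose front is the plat closure, on six strands, of
$$(\sigma_2\sigma_4\sigma_3^2)^2\sigma_2\sigma_4 .$$
It represents the mirror of $9_{46}$, the basic example of a nontrivial Lagrangian slice knot (see [CNS]). It is well known to bound two different discs. We show that there are no others.

**Theorem C.** *The knot $\Lambda_{946}$ has exactly two orientable Lagrangian fillings up to compactly supported Hamiltonian isotopy.*

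These results rest on the following comparison.

**Theorem D.** *Let $\Lambda$ be a Legendrian knot with $\mathrm{tb}=-1$ and $r=0$, and let $T$ be its positive transverse push-off. Then there is a bijection $\mathcal L(\Lambda)\simeq\mathcal S(T)$.*

**Remark 1.2.1.** That a Lagrangian filling can be perturbed to a symplectic one is classical; see [HS]. In the other direction, Breen and Zupan [BZ2] note that their conjecture on the quasipositivity of slice transverse knots implies the corresponding conjecture on Lagrangian sliceness; see also [BZ1]. I therefore do not claim the equivalence of the two *existence* problems as new. The content of Theorem D is the bijection on isotopy classes. Its proof uses the inflation of Lalonde and McDuff [LM].

**Remark 1.2.2.** Two questions are not settled here. We do not decide whether a smoothly slice Legendrian knot with $\mathrm{tb}=-1$ must bound a Lagrangian disc [CNS, BZ2]. Nor do we treat fillings of positive genus.

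Theorem D is proved in Section 2. Section 3 identifies $\mathcal S(T)$ with $\mathcal H(\beta)$, by a relative version of the arguments of Boileau–Orevkov [BO] and Kharlamov–Kulikov [KK]. Theorems A and C are proved in Section 4.

## 2 Thickening

We introduce a model containing both a Lagrangian plane and a symplectic plane. We then show that an embedding of either plane extends to the whole model after an isotopy, in an essentially unique way.

### 2.1 The linear model

In a second copy of $\mathbb C^2$, with coordinates $\zeta_j=|\zeta_j|e^{i\theta_j}$, put
$$P_\kappa=\{\zeta_2=\kappa\bar\zeta_1\},\qquad D_0=P_0,\qquad L_0=P_1,\qquad W=\bigcup_{0\le\kappa\le1}P_\kappa .$$
The plane $P_\kappa$ is symplectic for $\kappa<1$, and $L_0$ is Lagrangian. The set $W\cap S^3$ is an annulus. Its boundary consists of the transverse unknot $T_0=D_0\cap S^3$ and the Legendrian unknot $\Lambda_0=L_0\cap S^3$, both oriented by $\theta_1$. We have
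$$\mathrm{lk}(T_0,\Lambda_0)=-1=\mathrm{tb}(\Lambda_0).$$

The linear maps
$$g_s(\zeta_1,\zeta_2)=(\zeta_1\cosh s+\bar\zeta_2\sinh s,\ \zeta_2\cosh s+\bar\zeta_1\sinh s)$$
form the flow of a quadratic Hamiltonian $H$. For $s\ge0$ they do not decrease the norm on $W$, and
$$g_s(W)=\bigcup_{\tanh s\le\kappa\le1}P_\kappa .\tag{2.1}$$

Acting on rays, $g_s$ gives a contactomorphism of $S^3$. For large $s$ it moves the annulus into any given neighborhood of $\Lambda_0$. The Legendrian neighborhood theorem therefore provides a coorientation preserving contact embedding of a neighborhood $N\subset\{\zeta_1\neq0\}$ of the annulus into $S^3$, taking $\Lambda_0$ to $\Lambda$. It lifts to a homogeneous embedding
$$\Psi\colon\widehat N\to\mathbb C^2,\qquad \Psi^*\lambda=\lambda .$$

The circles $P_\kappa\cap S^3$ with $\kappa<1$ are positively transverse and converge to $\Lambda_0$. So the image of $T_0$ is a positive push-off of $\Lambda$, and we take it to be $T$.

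The annulus induces the contact framing of $\Lambda_0$, hence its image induces the contact framing of $\Lambda$. Since both knots have $\mathrm{tb}=-1$, we conclude:
$$\Psi\text{ takes the Seifert framing of }T_0\text{ to the Seifert framing of }T.\tag{2.2}$$

### 2.2 Charts

**Definition 2.2.1.** Let $K$ be one of $L_0$, $D_0$, $W$. A *chart along $K$* is a symplectic embedding $\Phi\colon U\to\mathbb C^2$ with the following properties.

- The open set $U$ contains $K$ and an end $\widehat{N'}\cap\{|\zeta|\ge R\}$, where $N'\subset N$ is a neighborhood of $W\cap S^3$.
- On this end, $\Phi=\Psi$.

We allow $U$ to be shrunk. Two charts are isotopic if they are joined by a path of charts with common $U$, $N'$ and $R$. The set of isotopy classes is denoted by $\mathcal E(K)$.

**Lemma 2.2.2.** *The map $\Phi\mapsto\Phi(K)$ induces bijections $\mathcal E(L_0)\to\mathcal L(\Lambda)$ and $\mathcal E(D_0)\to\mathcal S(T)$.*

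*Proof.* A compactly supported isotopy of Lagrangian or symplectic planes is induced by a compactly supported Hamiltonian isotopy of $\mathbb C^2$. In the Lagrangian case this holds because $H^1_c(\mathbb R^2)=0$. In the symplectic case the area of the moving part is constant by Stokes' theorem, so Moser's argument applies. In particular both maps are well defined.

Given a disc, $\Psi$ identifies its end with the end of $K$, and this identification extends to a diffeomorphism. When $K=D_0$, the extension can be made area preserving because $\Psi^*\lambda=\lambda$. The identification of symplectic normal bundles then extends as well, by (2.2). The relative Lagrangian and symplectic neighborhood theorems now produce a chart. This proves surjectivity.

For injectivity, the first paragraph reduces us to two charts with the same image of $K$. They differ by a germ $f$ of symplectomorphism along $K$, which preserves $K$ and is the identity outside a compact set.

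By Smale's theorem, $f|_K$ is isotopic to the identity with compact support. When $K=D_0$, Moser's argument makes this isotopy area preserving. Extending it to a Hamiltonian isotopy of the model, we may assume $f|_K=\mathrm{id}$.

The derivative of $f$ along $K$ is now a compactly supported map from $\mathbb R^2$ to the group of linear symplectic maps fixing $K$ pointwise. This group is a vector space for $L_0$ and is $SL_2(\mathbb R)$ for $D_0$, so its $\pi_2$ vanishes. We can thus deform the derivative to the identity. The neighborhood theorems with parameters then deform $f$ to the identity. ∎

Theorem D follows from this lemma and the next proposition.

**Proposition 2.2.3.** *The restriction map $\mathcal E(W)\to\mathcal E(K)$ is bijective for $K=L_0$ and for $K=D_0$.*

Both cases follow the same plan. Let $\Phi_u\colon U\to\mathbb C^2$, $u\in[0,1]$, be a path of charts along $K$. Suppose that for $u$ in a subset $E\subset\{0,1\}$ we are given an extension of $\Phi_u$ to a chart along $W$. We shall construct a family $\Phi_{u,\tau}$, $\tau\in[0,1]$, of charts along $K$, with $\Phi_{u,0}=\Phi_u$, such that

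$(*)$ over the set $\{\tau=1\}\cup\{u\in E\}$, the maps $\Phi_{u,\tau}$ form a continuous family of charts along $W$, equal to the given extensions at $\tau=0$.

Taking a constant path and $E=\emptyset$ gives surjectivity. Taking $E=\{0,1\}$ gives injectivity.

### 2.3 Thickening a Lagrangian disc

Let $K=L_0$. Choose a cut-off function supported in $\widehat{N'}\cap\{|\zeta|>R\}$. For $|\zeta|\ge R+1$ we require it to be invariant under dilations and equal to $1$ near $W$. Multiply $H$ by this function, push forward by $\Psi$, and extend by zero.

The resulting Hamiltonian vector field has linear growth, so it has a global flow $h_s$. For $s\geq 0$, the map $g_s$ sends $W\cap\{|\zeta|\ge R+2\}$ into itself. Hence $h_s\Psi=\Psi g_s$ on a conical neighborhood of this set, which can be chosen uniformly for bounded $s$.

By (2.1), there is an $s_1$ with $g_{s_1}(W)\subset U$. Put
$$\Phi_{u,\tau}=h_{\tau s_1}^{-1}\circ\Phi_u\circ g_{\tau s_1}.$$
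These are charts along $L_0$. They are defined along $W$ when $\tau=1$, by the choice of $s_1$. They are also defined along $W$ when $u\in E$, because $g_s(W)\subset W$. So $(*)$ holds.

### 2.4 Thickening a symplectic disc

Let $K=D_0$. This time we contract $W$ by maps which are not symplectic, and compensate by inflating the target along the disc.

We shrink the domains so that they are regular neighborhoods, lying in $\widehat{N'}$ outside a compact set. Choose $r_0>0$ such that the tube $\{|\zeta_2|\le 2r_0\}$ lies in $U$.

#### 2.4.1 The contraction

Fix $C>R^2$. Let $\rho(r)$ be a smooth nondecreasing function, equal to a multiple of $r^2$ near $0$ and to $C$ for $r\ge r_0$. Let $\chi_0\colon[0,\infty)\to[0,1]$ be a compactly supported function equal to $1$ on $[0,R_1]$. The number $R_1>R$ and the function $\chi_0$ will be specified below.

Define a diffeomorphism $m_\tau$ of the model which preserves $\zeta_1$ and $\theta_2$, and replaces $|\zeta_2|^2$ by
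$$|\zeta_2|^2+\tau\,\chi_0(|\zeta_1|)\,\rho(|\zeta_2|).$$
It is the identity on $D_0$ and wherever $|\zeta_1|$ is large. We have
$$m_\tau^*\lambda=\lambda+\tfrac{\tau}{2}\,\chi_0(|\zeta_1|)\,\rho(|\zeta_2|)\,d\theta_2 .\tag{2.3}$$

The set $W$ is defined by $\zeta_1\zeta_2\in[0,\infty)$ and $|\zeta_2|\le|\zeta_1|$. We claim that
$$m_\tau^{-1}(W)\subset W\quad\text{for all }\tau,\qquad m_1^{-1}(W)\subset U.\tag{2.4}$$
The first inclusion is clear. For the second, let $\zeta\in m_1^{-1}(W)$. If $|\zeta_1|\ge R$, then $\zeta$ lies in the end of $U$. Otherwise $\rho(|\zeta_2|)\le|\zeta_1|^2<C$, so $|\zeta_2|<r_0$ and $\zeta$ lies in the tube.

#### 2.4.2 An angular form

Write $D_u=\Phi_u(D_0)$. By (2.2), after shrinking $N$ there is a closed 1–form $\vartheta_\infty$ on $S^3\setminus T$ which corresponds to $d\theta_2$ on $N\setminus T_0$. We pull it back radially.

After a further shrinking of the domains, there is a smooth family of closed 1–forms $\vartheta_u$ on $\mathbb C^2\setminus D_u$ such that

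- $\vartheta_u=\vartheta_\infty$ outside a compact set;
- $\Phi_u^*\vartheta_u=d\theta_2$ on $U\setminus D_0$, and also on the domain of the given extension when $u\in E$.

Indeed, each of $\mathbb C^2\setminus D_u$, $S^3\setminus T$ and $U\setminus D_0$ has first homology $\mathbb Z$, generated by a meridian. The same holds for the complement of $D_0$ in a regular neighborhood of $W$. Start with any closed form on $\mathbb C^2\setminus D_u$ of period $2\pi$. It differs from each of the two prescribed forms by the differential of a function. The two regions have connected intersection, so the two functions can be made to agree there. Extend the resulting function and subtract its differential. The conditions are convex, so a partition of unity in $u$ gives a smooth family.

#### 2.4.3 Inflation

Let $\rho_u$ be the function on $\mathbb C^2$ equal to $\rho(|\zeta_2|)\circ\Phi_u^{-1}$ on the image of the tube, and to $C$ elsewhere. Then
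$$\eta_u=\tfrac12\rho_u\vartheta_u$$
is a smooth 1–form on all of $\mathbb C^2$. It is bounded in the Euclidean norm, because $\Psi$ is homogeneous and the tube has constant width.

Choose a function $\varrho$ on the target, homogeneous of degree one and smooth and positive away from $0$, with $\varrho\circ\Psi=|\zeta_1|$ on $\widehat{N'}$. Put $\chi=\chi_0(\varrho)$. We take $R_1$ so large that $\chi\circ\Phi_u=\chi_0(|\zeta_1|)$ on the whole domain of every $\Phi_u$. Now define
$$\omega_{u,\tau}=\omega+\tau\,d(\chi\eta_u)=(\omega+\tau\chi\,d\eta_u)+\tau\,d\chi\wedge\eta_u .$$

The term in parentheses equals $\omega$ outside the tube. In the tube it is the standard form of the model, with its $\zeta_2$ summand multiplied by a function $\ge1$. So it is nondegenerate, with inverse bounded independently of $\chi_0$, $u$ and $\tau$. We choose $\chi_0$ with $|\chi_0'|$ so small that the last term cannot destroy nondegeneracy. Then every $\omega_{u,\tau}$ is symplectic.

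Since $\chi\eta_u$ has compact support, Moser's argument gives compactly supported diffeomorphisms $\psi_{u,\tau}$ with $\psi_{u,0}=\mathrm{id}$ and $\psi_{u,\tau}^*\omega_{u,\tau}=\omega$. On the other hand, (2.3) gives $\Phi_u^*\omega_{u,\tau}=m_\tau^*\omega$. Therefore
$$\Phi_{u,\tau}=\psi_{u,\tau}^{-1}\circ\Phi_u\circ m_\tau^{-1}$$
is a symplectic embedding. It equals $\Psi$ far out on the end, so it is a chart along $D_0$. Property $(*)$ follows from (2.4).

This proves Proposition 2.2.3 and Theorem D. ∎

## 3 Braiding

### 3.1 Moving the end

Let $T_s$ be a transverse isotopy. Extend it to a contact isotopy of $S^3$, lift this to a homogeneous Hamiltonian isotopy, and cut off the Hamiltonian near the origin. The resulting symplectomorphisms $k_s$ identify the sets $\mathcal S(T_s)$ with one another.

Suppose that $\Sigma_s$ is a family of symplectic discs for $T_s$, conical outside a fixed compact set. Then their classes correspond under these identifications, because $k_s^{-1}(\Sigma_s)$ is a compactly supported isotopy.

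### 3.2 Braided discs

We now use coordinates $(z,w)$ on $\mathbb C^2$. Write $\pi(z,w)=z$ and $\omega=\omega_z+\omega_w$. Regard the braid $\beta\in B_n$ of Theorem A as a loop $\beta(\theta)$ of $n$–point subsets of $\mathbb C$, and put
$$C_\varepsilon=\{(te^{i\theta},\varepsilon tb): t>0,\ b\in\beta(\theta)\}.$$
After rescaling $\beta$, the surface $C_\varepsilon$ is nearly horizontal for $0<\varepsilon\le1$. It is then the cone on the transverse closure of $\beta$. By Section 3.1 we may assume $\widehat T=C_1$, and we may identify the sets $\mathcal S$ for all these values of $\varepsilon$.

A *braided disc* is a properly embedded oriented plane $\Sigma$, equal to $C_1$ outside a compact set, on which $\pi$ is an orientation preserving local diffeomorphism except at finitely many points. These points lie in distinct fibers. At each of them, $\Sigma$ is positively tangent to the fiber and has a nondegenerate simple branch point, whose monodromy is a positive half twist.

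Since $\mathrm{sl}(T)=-1$, every factorization of $\beta$ has $n-1$ entries, so the surface it describes is a disc. We use the following classical correspondence.

**Result** ([Ru, Ka]). *Braid monodromy induces a bijection from the set of braided discs, up to compactly supported isotopy through braided discs, to $\mathcal H(\beta)$.*

On a braided disc $\omega_z\ge0$, with equality only at the branch points, where $\omega_w>0$. Hence its image under $a_\varepsilon(z,w)=(z,\varepsilon w)$ is symplectic for all small $\varepsilon$, uniformly in compact families. This defines a map
$$\mathcal H(\beta)\to\mathcal S(T).\tag{3.1}$$

**Proposition 3.2.1.** *The map (3.1) is bijective.*

### 3.3 Proof of the proposition

#### 3.3.1 A fibration adapted to a symplectic disc

Fix a tame, dilation invariant almost complex structure $J_\infty$ on $\mathbb C^2\setminus0$ which makes $\pi$ and $C_1$ holomorphic, and which is standard outside a thin conical neighborhood of $C_1$. It exists because $C_1$ is nearly horizontal.

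Let $\Sigma$ be a symplectic disc for $T$. Call $J$ *admissible* if it is tamed by $\omega$, preserves $T\Sigma$, and equals $J_\infty$ outside a compact set. The admissible structures form a nonempty contractible space.

Take a large disc $\mathbb D$ in the $z$–plane. Over $\mathbb D$ the structure $J$ is standard for large $|w|$. So it extends to $\mathbb D\times\mathbb{CP}^1$, where it is tamed by a product form. The vertical spheres near $\partial\mathbb D$ are $J$–holomorphic. By positivity of intersections, no other sphere in their class meets them, and this class cannot split.

By the theorem of Gromov and McDuff [Gr, Mc], the $J$–holomorphic spheres in this class are therefore the fibers of a smooth fibration $\pi_J$. We parametrize the fibers by their intersection with $\{w=\infty\}$, and extend $\pi_J$ by $\pi$ outside $\mathbb D$.

The disc $\Sigma$ meets these fibers positively. A tangency of higher order, or two tangencies in one fiber, is a condition of real codimension two on $J$. So neither occurs for generic $J$, nor along a generic path of admissible structures for a path of discs.

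For large $|w|$ the fibers of $\pi_J$ are graphs $z=z_0+O(1/w)$. Cutting off the error term far from $\Sigma$, we obtain a fibration $\pi'$ of $\mathbb C^2$ by symplectic planes. It equals $\pi_J$ near $\Sigma$ and $\pi$ outside a compact set.

The group $\mathrm{Diff}_c(\mathbb R^2)$ is contractible. Hence there is a compactly supported diffeomorphism $F$ of $\mathbb C^2$ with $\pi\circ F=\pi'$, unique up to isotopy among such maps. For generic $J$, the surface $\Sigma'=F(\Sigma)$ is a braided disc.

#### 3.3.2 Injectivity

The construction just given works along generic paths. So the Hurwitz class of $\Sigma'$ depends only on the class of $\Sigma$ in $\mathcal S(T)$, and it is unchanged as the end moves through the cones $C_\varepsilon$.

Now start with a braided disc, normalized to be a complex curve near its branch points. Choose an almost complex structure making both this disc and $\pi$ holomorphic. We take it to be standard on the fibers and near the branch points, and equal to $J_\infty$ at infinity. Its push-forward by $a_\varepsilon$ is tame for small $\varepsilon$, and for this structure $\pi_J=\pi$. So we recover the Hurwitz class we started with, and (3.1) has a left inverse.

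#### 3.3.3 Surjectivity

Keep the notation of Section 3.3.1 and put
$$\omega_s=(1-s)F_*\omega+s\omega,\qquad s\in[0,1].$$
These forms are closed, positive on the vertical planes, and equal to $\omega$ outside a compact set. We have
$$(\omega_s+k\omega_z)^2=\omega_s^2+2k\,\omega_z\wedge\omega_s .$$
Hence $\omega_s+k\omega_z$ is symplectic, and positive on $\Sigma'$, in two situations: for $s=0$ and every $k\ge0$, and for every $s$ once $k$ is large.

First increase $k$ from $0$ to a large value $k_1$, then increase $s$ from $0$ to $1$. Push the form and the surface forward by
$$b_k(z,w)=(\sqrt{1+k}\,z,\ w).$$
We obtain a path of symplectic forms equal to $\omega$ outside a compact set, each with a symplectic disc whose end is one of the cones $C_\varepsilon$. The path runs from $(F_*\omega,\Sigma')$ to $(\omega,b_{k_1}\Sigma')$.

Apply Moser's argument backwards from the final point. This produces a path of $\omega$–symplectic discs from $G(\Sigma)$ to $b_{k_1}\Sigma'$, where $G$ is a compactly supported symplectomorphism of $\mathbb C^2$. The group of these is connected [Gr], so $G(\Sigma)$ is isotopic to $\Sigma$.

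Finally, $b_{k_1}\Sigma'$ is a dilate of $a_\varepsilon\Sigma'$ for $\varepsilon=(1+k_1)^{-1/2}$. By Section 3.1, the class of $\Sigma$ lies in the image of (3.1). ∎

## 4 Proof of the main theorems

### 4.1 The proof of Theorem A

Theorem D and Proposition 3.2.1 give bijections $\mathcal L(\Lambda)\simeq\mathcal S(T)\simeq\mathcal H(\beta)$. This proves Theorem A, and Corollary B follows. ∎

### 4.2 The proof of Theorem C

Since $\mathrm{tb}(\Lambda_{946})=-1$, every orientable filling is a disc. So we have to count Hurwitz classes. We first count them in a quotient of the braid group, and then control their lifts.

#### 4.2.1 The braid

Consider the $8\times8$ grid diagram, with rows numbered from the bottom, whose oriented vertical segments are, from left to right,
$$1\to6,\quad7\to4,\quad5\to8,\quad6\to2,\quad3\to7,\quad4\to1,\quad2\to5,\quad8\to3 .$$
Vertical segments pass over horizontal ones. Rotating the diagram counterclockwise by $45^\circ$ gives the front of $\Lambda_{946}$.

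Replace each horizontal segment that points left by the two complementary rays. The result is a braid whose closure is the transverse push-off [KN]. Here the rows concerned are $1,3,5,7$. Writing $a,b,c$ for $\sigma_1,\sigma_2,\sigma_3\in B_4$, we read off
$$a^{-1}b^{-1}\cdot cb\cdot c^{-1}\cdot ba\cdot b^{-1}\cdot a\cdot cb .$$

Move the last letter to the front and use $ba^{-1}b^{-1}=a^{-1}b^{-1}a$. Then move the first letter to the end and use $bab^{-1}=a^{-1}ba$. With $p=ac=ca$, we arrive at the conjugate braid
$$\beta=b^{-1}p\,b\,p^{-1}b\,p .$$
It has the two factorizations
$$\mathbf F_1=(b^{-1}ab,\ b^{-1}cb,\ p^{-1}bp),\qquad \mathbf F_2=(b^{-1}p\,b\,p^{-1}b,\ a,\ c).$$

The Garside element $\Delta=pbpb=bpbp$ commutes with $p$ and $b$. Therefore
$$bp^3b^2\cdot\beta=bp^2(pbpb)p^{-1}bp=\Delta^2 .\tag{4.1}$$

#### 4.2.2 Factorizations in $SL_2(\mathbb Z)$

For a primitive vector $v\in\mathbb Z^2$, let $t_v(u)=u+\det(v,u)\,v$. There is a homomorphism $B_4\to SL_2(\mathbb Z)$ sending $a$ and $c$ to $t_{(1,0)}$, and $b$ to $t_{(0,1)}$. It takes $\beta$ to
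$$g=\begin{pmatrix}-5&-6\\-9&-11\end{pmatrix},$$
and it takes our two factorizations to
$$\bar{\mathbf F}_1=(t_{(1,1)},t_{(1,1)},t_{(-2,1)}),\qquad\bar{\mathbf F}_2=(t_{(2,3)},t_{(1,0)},t_{(1,0)}).$$

The next lemma is proved by a descent of Markov type. For related results on factorizations of 3–braids, see Orevkov [Or].

**Lemma 4.2.3.** *Every triple $(t_{v_1},t_{v_2},t_{v_3})$ with product $g$ is Hurwitz equivalent to exactly one of $\bar{\mathbf F}_1$ and $\bar{\mathbf F}_2$.*

*Proof.* Hurwitz moves preserve the lattice spanned by the $v_i$. This lattice is $\{(m,n):m\equiv n \bmod 3\}$ for $\bar{\mathbf F}_1$ and $\{(m,n):n\equiv0\bmod 3\}$ for $\bar{\mathbf F}_2$. So the two are inequivalent. It remains to show that there are at most two classes.

Let $x\ge y\ge z\ge0$ be the three numbers $|\det(v_i,v_j)|$. Expanding the trace of the product, which is $-16$, gives
$$x^2+y^2+z^2\pm xyz=18 .$$
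Choose a triple in the given class with $x+y+z$ minimal.

Suppose that $z>0$ and that the sign is negative. A Hurwitz move replaces $x$ by $|yz-x|$ and keeps $y$ and $z$. Minimality gives $x\le yz/2$, hence $z\ge2$. The left hand side is a decreasing function of $x$ on $[y,yz/2]$, so it is at most
$$y^2(2-z)+z^2\le z^2(3-z)\le4 .$$
This is a contradiction.

Suppose that $z>0$ and that the sign is positive. If $z=1$, then $x^2+xy+y^2=17$, which is impossible modulo $3$. If $z=2$, then $(x+y)^2=14$. If $z\ge3$, the left hand side exceeds $18$.

Thus $z=0$ and $x=y=3$. After Hurwitz moves the triple is $(t_u,t_u,t_v)$ with $\det(u,v)=3$. Up to the action of $SL_2(\mathbb Z)$, we have $u=(1,0)$ and $v=(1,3)$ or $(2,3)$.

Two such triples in the same orbit, both with product $g$, differ by conjugation by an element of the centralizer of $g$. No proper power of a hyperbolic element of $SL_2(\mathbb Z)$ has trace $\pm16$: the smallest absolute values that occur are $7$, $14$ and $18$. So the centralizer is $\{\pm g^k\}$. Conjugating a tuple by its own product is a Hurwitz equivalence, and the lemma follows. ∎

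#### 4.2.4 Lifting to the braid group

Let $\Gamma$ be the pure mapping class group of the torus with two marked points. By the Birman–Hilden theorem, sending $a,b,c$ to the Dehn twists along a chain of three curves identifies $B_4/\langle\Delta^2\rangle$ with $\Gamma$. If the marked points are replaced by boundary components, $\Delta^2$ becomes the product of the two boundary twists. Forgetting the second marked point gives the homomorphism to $SL_2(\mathbb Z)$ used above.

**Lemma 4.2.5.** *Each $\bar{\mathbf F}_i$ is the image of at most two factorizations of $\beta$.*

*Proof.* Take a factorization of $\beta$ with image $\bar{\mathbf F}_i$, and put the nine letters of $bp^3b^2$ in front of it. By (4.1), this defines a genus one Lefschetz fibration $f\colon Z\to S^2$ with irreducible fibers and two disjoint sections $S_0$ and $S$, both of square $-1$. The base is the union of a disc $\mathbb D_+$ containing the first nine critical values and a disc $\mathbb D_-$ containing the last three.

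Any other factorization with the same image gives the same $(Z,f,S_0)$. Its second section $S'$ is disjoint from $S_0$, has square $-1$, and agrees with $S$ over $\mathbb D_+$.

*There are at most two possibilities for $[S']$.* The group $H_2(f^{-1}(\mathbb D_-))$ is generated by the fiber class $F$ and the class $Q$ of the sphere formed from the two equal vanishing cycles. We have $Q^2=-2$ and $Q\cdot S_0=0$. Write $[S']=[S]+mQ+kF$. Intersecting with $S_0$ gives $k=0$. Comparing squares then gives $m=0$ or $m=S\cdot Q$.

*The class $[S']$ determines the factorization.* Suppose that two factorizations give homologous sections $S'$ and $S''$. Choose a path $J_t$ of almost complex structures making $f$ and $S_0$ holomorphic, such that $S'$ is $J_0$–holomorphic and $S''$ is $J_1$–holomorphic. The Thurston–Gompf construction gives one symplectic form taming all the $J_t$.

A limit of holomorphic sections in the class $[S']$ consists of a section in some class $[S']-kF$, with $k\geq0$, together with fiber components. This section is an embedded sphere with $c_1=1$, since $c_1(F)=0$. So its square $-1-2k$ equals $-1$, and there is no bubbling.

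Embedded holomorphic spheres of square $-1$ are automatically regular, and they are unique in their homology class. We therefore obtain an isotopy of sections from $S'$ to $S''$. It avoids $S_0$ by positivity of intersections.

It follows that the two tuples of twelve Dehn twists are simultaneously conjugate in $\Gamma$. The conjugating element commutes with the first nine entries, which include the generators $a,b,c$. Hence the tuples are equal in $\Gamma$. Two half twists with the same image in $B_4/\langle\Delta^2\rangle$ are equal, since they have the same exponent sum. So the two factorizations coincide. ∎

#### 4.2.6 Conclusion

By Lemma 4.2.3, every factorization of $\beta$ is Hurwitz equivalent to one whose image is $\bar{\mathbf F}_1$ or $\bar{\mathbf F}_2$.

We already know two factorizations with image $\bar{\mathbf F}_i$: the tuple $\mathbf F_i$, and the tuple obtained from it by exchanging its two adjacent commuting entries. They differ by one Hurwitz move, and by Lemma 4.2.5 there are no others.

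The tuples $\mathbf F_1$ and $\mathbf F_2$ are inequivalent because their images are. So $\mathcal H(\beta)$ has exactly two elements, and Theorem C follows from Theorem A. ∎
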